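\documentclass[11pt]{amsart}

\usepackage[margin=3.2cm]{geometry}
\usepackage{amssymb,amsmath}
\usepackage{hyperref}

\numberwithin{equation}{section}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{prop}[equation]{Proposition}
\newtheorem{cor}[equation]{Corollary}
\newtheorem{lemma}[equation]{Lemma}
\theoremstyle{definition}
\newtheorem{rems}[equation]{Remarks}

\newcommand{\IC}{\mathbb C}
\newcommand{\eps}{\varepsilon}
\newcommand{\area}{\operatorname{area}}
\newcommand{\ind}{\operatorname{ind}}
\newcommand{\Ric}{\operatorname{Ric}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\SL}{\operatorname{SL}}

\begin{document}

\title[Eigenvalues, handles, and the Morse index]{Eigenvalues, handles, and the Morse index of minimal surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that a closed, orientable, two-sided minimal surface of genus $\gamma$ and Morse index $k$ in a three-manifold of non-negative scalar curvature satisfies $\gamma\le 16k+1$.
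If the Ricci curvature is positive, then $\gamma\le 4k$.
This establishes the three-dimensional case of a conjecture of Schoen, Marques, and Neves, with a constant that does not depend on the ambient metric.
The proof rests on an upper bound, valid for all Laplace eigenvalues at once, for the amount by which handles can raise an eigenvalue normalized by area.
\end{abstract}

\maketitle

\section{Introduction}

Let $(\Sigma,g)$ be a closed, connected Riemannian surface and write
$$
0=\lambda_0(\Sigma,g)<\lambda_1(\Sigma,g)\le\lambda_2(\Sigma,g)\le\dots
$$
for the eigenvalues of its non-negative Laplacian $\Delta$.
Matthiesen and Siffert \cite{MS} computed how $\lambda_1(\Sigma,g)\area(\Sigma,g)$ responds to attaching one thin handle or cross cap.
Their aim was to show that more topology makes the supremum of this quantity strictly larger, which is now a theorem of Petrides \cite{Pet} and Karpukhin--Petrides--Stern \cite{KPS}.
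This article is about the opposite estimate.
We ask how much a handle can contribute \emph{at most} to $\lambda_k(\Sigma,g)\area(\Sigma,g)$, uniformly in $k$.

For $k=1$ and large genus $\gamma$, the Yang--Yau inequality \cite{YY}, combined with Brill--Noether theory, allows $4\pi$ per handle.
This was lowered by Karpukhin--Vinokurov \cite{KV} and Ros \cite{Ros23}.
For general $k$, Korevaar \cite{Kor} proved a bound $Ck(\gamma+1)$ and Hassannezhad \cite{Has} a bound $C(k+\gamma)$, with large unspecified constants.
On the sphere the optimal bound is $8\pi k$ \cite{KNPP}.

\smallskip

The size of the constant in front of $\gamma$ matters in the theory of minimal surfaces.
As we recall below, each handle of a minimal surface adds at least $4\pi$ to the integral of the potential of its Jacobi operator if the ambient scalar curvature is non-negative.
If handles contribute less than this to the eigenvalues, they have to create unstable directions.
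This leads to the following question.

\medskip

\emph{Is the genus of a closed minimal surface in a positively curved three-manifold bounded by a constant multiple of its Morse index?}

\medskip

Schoen, Marques, and Neves conjectured that in a closed manifold of positive Ricci curvature the first Betti number of a closed, embedded, orientable minimal hypersurface is at most a constant times its index, the constant depending on the ambient metric; see \cite{Mar,Nev,ACS}.
For surfaces, the cases of index zero and one go back to Schoen--Yau \cite{SY} and Yau \cite{Yau}.
Linear bounds were proved by means of harmonic one-forms in flat tori by Ros \cite{Ros06}, in round spheres by Savo \cite{Sav}, and in manifolds with suitable isometric embeddings by Ambrozio--Carlotto--Sharp \cite{ACS}.
In a closed three-manifold of positive scalar curvature, Chodosh--Ketover--Maximo \cite{CKM} showed by compactness that a bound on the index implies some bound on genus and area.
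Song \cite{Son} obtained an estimate that is linear in the index, with a constant depending on the area.

\subsection{The Jacobi operator}

Surfaces are connected unless we say otherwise.
For $V\in L^\infty(\Sigma)$ let
$$
Q_V(u)=\int_\Sigma |du|^2-Vu^2 ,
$$
and let $\ind(V)$ be the largest dimension of a subspace of $W^{1,2}(\Sigma)$ on which $Q_V$ is negative definite.

Suppose that $\Sigma$ is minimally immersed in a Riemannian three-manifold $N$ and two-sided, with unit normal $\nu$ and second fundamental form $A$.
Its Morse index is $\ind(\Sigma)=\ind(V_\Sigma)$, where $V_\Sigma=\Ric(\nu,\nu)+|A|^2$.
If $R$ is the scalar curvature of $N$ and $K$ the Gauss curvature of $\Sigma$, the Gauss equation gives
\begin{equation}\label{eq_gauss}
V_\Sigma=\tfrac12\left(R+|A|^2\right)-K=R-\Ric(\nu,\nu)-2K .
\end{equation}
Note that $R-\Ric(\nu,\nu)$ is the trace of $\Ric$ over $T\Sigma$.

\subsection{Main results}

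Our main result requires no assumption on $N$.

\begin{theorem}\label{main_1}
Let $\Sigma$ be a closed, orientable, two-sided minimal surface of genus $\gamma$ immersed in a Riemannian three-manifold.
If $\gamma\ge1$, then
\begin{align}
\gamma-1+\frac{3}{8\pi}\int_\Sigma\left(R+|A|^2\right)&\le 16\ind(\Sigma),\label{eq_main_scal}\\
\gamma-1+\frac{5}{24\pi}\int_\Sigma\left(R-\Ric(\nu,\nu)\right)&\le \frac{32}{9}\ind(\Sigma).\label{eq_main_ric}
\end{align}
If $\gamma=0$, then $\int_\Sigma(R+|A|^2)\le 32\pi\ind(\Sigma)+8\pi$.
\end{theorem}

\begin{cor}\label{cor_main}
Let $\Sigma\to N$ be as in Theorem \ref{main_1}.
\begin{itemize}
\item[(i)] If $\Ric>0$, then $\gamma\le 4\ind(\Sigma)$.
\item[(ii)] If $R\ge0$, then $\gamma\le16\ind(\Sigma)+1$.
If $R\ge R_0>0$, then also
$$R_0\area(\Sigma)\le\tfrac{128\pi}{3}\ind(\Sigma)+8\pi .$$
\item[(iii)] If $N$ is closed, there is $C=C(N)$ such that $\gamma\le\frac{32}{9}\ind(\Sigma)+C\area(\Sigma)$.
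\end{itemize}
\end{cor}

A closed three-manifold of positive Ricci curvature is orientable, so orientable surfaces in it are two-sided.
Part (i) therefore proves the conjecture in dimension three.
Part (ii) shows that the scalar curvature is already enough, and extends the Schoen--Yau theorem on stable surfaces to every index.
Part (iii) is a converse to the inequality $\ind(\Sigma)\le C(\gamma+\area(\Sigma))$ of Ejiri--Micallef \cite{EM}.

\smallskip

The method also controls cross caps and boundary components.
For earlier results on the free boundary problem, under extrinsic assumptions, see \cite{ACS2}.

\begin{theorem}\label{main_2}
Let $N$ be a Riemannian three-manifold with $R\ge0$.
\begin{itemize}
\item[(i)] A closed, non-orientable, two-sided immersed minimal surface $\Sigma$ satisfies $-\chi(\Sigma)\le720\ind(\Sigma)$.
\item[(ii)] If $N$ has weakly mean convex boundary, then a compact, orientable, two-sided immersed free boundary minimal surface $\Sigma$ of genus $\gamma$ with $b$ boundary components satisfies $\gamma+\frac32b\le16\ind(\Sigma)+3$.
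\end{itemize}
\end{theorem}

\begin{rems}
1) The constants are not claimed to be optimal, and we prove nothing about hypersurfaces of higher dimension.
The Schwarz P surface in a flat torus has genus three and index one \cite{Ross}, so $32/9$ cannot be replaced by a number below $2$ in \eqref{eq_main_ric}.

2) Two-sidedness is necessary for a universal bound.
In the round lens space $L(2n,1)$, an area minimizer in the non-zero homology class modulo two is stable.
It has a one-sided component with at least $n$ cross caps by \cite{BW}.

3) For a bumpy metric on a closed orientable three-manifold, Chodosh--Mantoulidis \cite{CM} construct for each $p$ a possibly disconnected two-sided minimal surface of index $p$, area $O(p^{1/3})$, and genus at least $p/6-O(p^{1/3})$.
Summing Corollary \ref{cor_main}(iii) over the components shows that the genus is at most $\frac{32}9p+O(p^{1/3})$.
Hence it grows exactly linearly in $p$.

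4) If $\Sigma$ has constant mean curvature $H=\tr A$, then \eqref{eq_gauss} holds with $R+H^2$ in place of $R$, and so does Theorem \ref{main_1}.
Here $\ind(\Sigma)$ is the index of the Jacobi operator, which exceeds the volume constrained index by at most one.
\end{rems}

The eigenvalue estimate behind these results takes the form of a comparison theorem.
For a geodesic ball $B$ in a simply connected surface of constant curvature, let $\lambda_{\rm rad}(B)$ be the smallest positive Neumann eigenvalue that has a rotationally symmetric eigenfunction.

\begin{theorem}\label{main_3}
Let $(\Sigma,g)$ be a closed orientable surface of genus $\gamma$ and let $k\ge1$.
Let $B$ be a ball of area $\area(\Sigma,g)/k$ in the simply connected surface of constant curvature $2\pi\chi(\Sigma)/\area(\Sigma,g)$.
Then $\lambda_k(\Sigma,g)\le\lambda_{\rm rad}(B)$.
Moreover, for $\gamma\ge1$,
\begin{equation}\label{eq_explicit}
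\lambda_k(\Sigma,g)\area(\Sigma,g)\le4\pi\left(\sqrt k+\sqrt{k+\tfrac{\gamma-1}2}\,\right)^2 .
\end{equation}
\end{theorem}

For $\gamma=0$ and $k=1$ the ball is the whole sphere, and we recover Hersch's inequality.
For us, the point of \eqref{eq_explicit} is that it allows only about $2\pi$ per handle when $k/\gamma$ is small.

\subsection{Main problems and ideas}

Test functions for $\lambda_1$ are classically obtained from a holomorphic map, which is moved by a projective transformation until it is balanced \cite{YY,BLY}.
There are three obstacles to using them here.

First, a test function for $\lambda_k$ should be orthogonal to $k$ eigenfunctions, while balancing only takes care of the constants.
We do not try to arrange orthogonality.
Our test function is a map $T$ into the non-negative Hermitian $m\times m$ matrices.
Once $T$ is balanced, a Bessel type inequality shows that no single eigenfunction captures much of its $L^2$-norm.
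This is in the spirit of Kr\"oger's averaging argument for Euclidean domains \cite{Kro}.

Second, the projection onto the tautological line of a curve in $\IC P^{m-1}$ leads to $4\pi$ per handle, which just fails to be enough for the scalar curvature.
For $k=1$, Ros \cite{Ros22,Ros23} and Karpukhin--Vinokurov \cite{KV} improved on this by bringing in the tangent lines of the curve.
We use the complete osculating flag with arbitrary weights and let $m\to\infty$.
The weights then become a function $t$ of one variable, and the Pl\"ucker degrees turn into the square of the isoperimetric profile of the model surface.
The optimization over $t$ is the one used by Carlen--Loss \cite{CL} for the sharp Nash inequality.

Third, $V_\Sigma$ may change sign.
We deal with this by a variational argument of Grigor'yan--Nadirashvili--Sire \cite{GNS}.

\smallskip

\textbf{Outline.}
Section \ref{sec_flags} computes the energy of osculating flags.
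The test functions are constructed in Section \ref{sec_test}, and we pass to the limit in Section \ref{sec_limit}.
The main results are deduced in Section \ref{sec_proofs}.
Appendix \ref{sec_app} contains the reduction to non-negative potentials.

\section{Energy estimates for osculating flags}\label{sec_flags}

In this section and the next, $\Sigma$ is a closed Riemann surface of genus $\gamma$ with a smooth conformal metric, and $G=\gamma-1$.
Matrices carry the Hilbert--Schmidt norm.

Fix $m\ge2$ and a holomorphic line bundle $L$ of degree $m+G$.
By the Riemann--Roch theorem, $L$ has $m$ linearly independent holomorphic sections.
In a local coordinate $z$ and a local frame of $L$ they form a holomorphic map $f$ with values in $\IC^m$.
For $1\le j\le m$ put
$$
w_j=f\wedge f'\wedge\dots\wedge f^{(j-1)} .
$$
These local expressions define a holomorphic section of $L_j\otimes\Lambda^j\IC^m$, where $L_j=L^j\otimes(T^*\Sigma)^{j(j-1)/2}$.
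We have
\begin{equation}\label{eq_degree}
\deg L_j=j(m+G)+j(j-1)G=j(m+jG).
\end{equation}
If $\xi_1,\dots,\xi_j$ are linearly independent covectors, then $(\xi_1\wedge\dots\wedge\xi_j)(w_j)$ is the Wronskian of the linearly independent holomorphic functions $\xi_i(f)$.
Therefore
\begin{equation}\label{eq_wronskian}
(\xi_1\wedge\dots\wedge\xi_j)(w_j)\not\equiv0 .
\end{equation}
In particular, away from the finitely many zeros of $w_m$, the spaces
$$
E_j=\operatorname{span}\left(f,f',\dots,f^{(j-1)}\right)
$$
form a complete flag in $\IC^m$.
Dividing $w_j$ by a power of $z$ near each of its zeros, we extend $E_j$ to a holomorphic subbundle of $\Sigma\times\IC^m$.
Let $\Pi_j$ be the orthogonal projection onto $E_j$.
It is a smooth map from $\Sigma$ to the Hermitian matrices.

The next lemma is a version of the classical Pl\"ucker formulas.

\begin{lemma}\label{lem_energy}
For real numbers $a_1,\dots,a_{m-1}$, the map $T=\sum_ja_j\Pi_j$ satisfies
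$$
\int_\Sigma|dT|^2\le4\pi\sum_{j=1}^{m-1}a_j^2\,j(m+jG).
$$
\end{lemma}

\begin{proof}
We compute at a point $z=0$ with $w_m(0)\ne0$.
Choose a holomorphic frame of $E_j$, written as an $m\times j$ matrix $e$, with $e^*e=I$ and $e^*e'=0$ at $z=0$.
The second condition can be achieved by multiplying the frame from the right by $I+zB$ for a constant matrix $B$.
From $\Pi_j=e(e^*e)^{-1}e^*$ we find at $z=0$ that
\begin{equation}\label{eq_derivative}
\partial_z\Pi_j=e'e^*,\qquad
|\partial_z\Pi_j|^2=|e'|^2=\partial_z\partial_{\bar z}\log\det(e^*e)=\partial_z\partial_{\bar z}\log|w_j|^2 .
\end{equation}
As $\Pi_j$ is Hermitian, its energy density is $4|\partial_z\Pi_j|^2\,dx\,dy$.
The Poincar\'e--Lelong formula and \eqref{eq_degree} thus give
$$
\int_\Sigma|d\Pi_j|^2=4\pi(\deg L_j-n_j)\le4\pi j(m+jG),
$$
where $n_j\ge0$ is the number of zeros of $w_j$, counted with multiplicity.

By \eqref{eq_derivative}, the matrix $\partial_z\Pi_j$ vanishes on $E_j^\perp$.
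It sends $v\in E_j$ to the $E_j^\perp$-component of the derivative of any holomorphic section of $E_j$ through $v$.
Derivatives of sections of $E_{j-1}$ lie in $E_j$, and derivatives of sections of $E_j$ lie in $E_{j+1}$.
Hence, with $\ell_j=E_j\cap E_{j-1}^\perp$ and $E_0=0$, the matrix $\partial_z\Pi_j$ maps the line $\ell_j$ to $\ell_{j+1}$ and vanishes on $\ell_j^\perp$.
The lines $\ell_j$ are mutually orthogonal, so the matrices $\partial_z\Pi_j$ are mutually orthogonal as well.
This gives $|dT|^2=\sum_ja_j^2|d\Pi_j|^2$, and the lemma follows.
\end{proof}

\section{Construction of test functions}\label{sec_test}

By a \emph{weight} on a closed surface we mean a probability measure with bounded density.
We fix a weight $\mu$ on $\Sigma$.

\subsection{Balancing the flag}

Replacing $f$ by $hf$ with $h\in\SL(m,\IC)$ amounts to choosing another basis for our space of sections, so Lemma \ref{lem_energy} continues to apply.
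We write $\Pi_j^h$ for the orthogonal projection onto $hE_j$.
The following lemma is a variant of the balancing results in \cite{BLY,BG}.

\begin{lemma}\label{lem_balance}
Let $a_1,\dots,a_{m-1}\ge0$.
There is $h\in\SL(m,\IC)$ such that $\int_\Sigma\sum_ja_j\Pi_j^h\,d\mu$ is a multiple of the identity.
\end{lemma}

\begin{proof}
We may assume that some $a_j$ is positive.
Let $h$ act on $\Lambda^j\IC^m$ in the usual way and consider the smooth function
$$
\Psi(h)=\sum_{j=1}^{m-1}a_j\int_\Sigma\log\frac{|hw_j|}{|w_j|}\,d\mu
$$
on $\SL(m,\IC)$.
We show that it attains its minimum.

Fix Hermitian metrics on the bundles $L_j$.
For a non-zero holomorphic section $s$ of $L_j$ we have $\Delta\log|s|\le C$ in the sense of distributions, with $C$ independent of $s$.
By Green's representation formula, the maximum of $\log|s|$ exceeds its mean value by at most a constant.
Since $\log|s|-\log\max|s|$ is non-positive and $\mu$ has bounded density, it follows that
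$$
\int_\Sigma\log|s|\,d\mu\ge\log\max_\Sigma|s|-C .
$$
As $(\xi_1,\dots,\xi_j)$ ranges over all orthonormal tuples of covectors, the sections $(\xi_1\wedge\dots\wedge\xi_j)(w_j)$ form a compact subset of $H^0(L_j)$.
This set does not contain $0$ by \eqref{eq_wronskian}.
Since $|w_j|$ is bounded, we obtain
\begin{equation}\label{eq_uniform}
\int_\Sigma\log\frac{|(\xi_1\wedge\dots\wedge\xi_j)(w_j)|}{|w_j|}\,d\mu\ge-C
\end{equation}
uniformly in the tuple.

Let $\sigma_1\ge\dots\ge\sigma_m$ be the singular values of $h$.
The singular value decomposition provides orthonormal covectors with
$$
|hw_j|\ge\sigma_1\cdots\sigma_j\,|(\xi_1\wedge\dots\wedge\xi_j)(w_j)| .
$$
The sequence $j\mapsto\log(\sigma_1\cdots\sigma_j)$ is concave and vanishes at $j=0$ and $j=m$.
It is therefore at least $\frac1m\log\sigma_1$ for $1\le j\le m-1$.
Together with \eqref{eq_uniform} this yields
$$
\Psi(h)\ge\frac1m\Big(\sum_ja_j\Big)\log\sigma_1-C .
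$$
Thus $\Psi$ has compact sublevel sets, and there is a minimizer $h$.

For a trace free Hermitian matrix $X$ we now have
$$
0=\frac d{d\eps}\Big|_{\eps=0}\Psi(e^{\eps X}h)=\sum_ja_j\int_\Sigma\tr(X\Pi_j^h)\,d\mu ,
$$
which is the assertion.
\end{proof}

\subsection{The contribution of a single eigenfunction}

The following lemma replaces the orthogonality conditions.
It does not use the complex structure or the orientation of $\Sigma$.

\begin{lemma}\label{lem_bessel}
Let $T$ be a continuous map from $\Sigma$ to the non-negative Hermitian $m\times m$ matrices.
Assume that $\tr T=\tau$ is constant and that $\int T\,d\mu=\frac\tau mI$.
Then every real function $\phi$ with $\int\phi^2d\mu=1$ satisfies
$$
\Big|\int_\Sigma\phi\,T\,d\mu\Big|^2\le\frac{\tau^2}m .
$$
\end{lemma}

\begin{proof}
Let $X=\int\phi\,T\,d\mu$, which is Hermitian.
The Cauchy--Schwarz inequality for $T^{1/2}$ and $XT^{1/2}$ gives $(\tr TX)^2\le\tau\tr(TX^2)$ at every point.
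Hence
$$
|X|^4=\Big(\int\phi\,\tr(TX)\,d\mu\Big)^2\le\int(\tr TX)^2d\mu\le\tau\int\tr(TX^2)\,d\mu=\frac{\tau^2}m|X|^2 .\qedhere
$$
\end{proof}

\section{The limit inequality}\label{sec_limit}

From now on $\Sigma$ is any closed surface with a smooth metric, and $\mu$ is a weight.
The map $W^{1,2}(\Sigma)\to L^2(\mu)$ is compact and has dense image.
The Dirichlet energy thus has eigenvalues $0=\lambda_0(\mu)<\lambda_1(\mu)\le\dots$ with respect to $L^2(\mu)$, with orthonormal eigenfunctions $\phi_0,\phi_1,\dots$, and
\begin{equation}\label{eq_rayleigh}
\lambda_k(\mu)\left(\int u^2d\mu-\sum_{i=0}^{k-1}\Big(\int u\phi_i\,d\mu\Big)^2\right)\le\int_\Sigma|du|^2
\end{equation}
for all $u\in W^{1,2}(\Sigma)$.
If $\mu$ is the normalized area measure of $g$, then $\lambda_k(\mu)=\lambda_k(\Sigma,g)\area(\Sigma,g)$.

For $k\ge1$ we put
$$
(\kappa,G)=
\begin{cases}
(k,\gamma-1)&\text{if $\Sigma$ is orientable of genus $\gamma$,}\\
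(2k,-\chi(\Sigma))&\text{if $\Sigma$ is non-orientable.}
\end{cases}
$$
In both cases $G\ge-1$.

\begin{prop}\label{prop_limit}
Let $t\colon[0,\infty)\to[0,\infty)$ be non-increasing, integrable, continuous, and piecewise $C^1$.
Then
\begin{equation}\label{eq_limit}
\lambda_k(\mu)\left(\int_0^\infty t^2\,ds-\kappa\Big(\int_0^\infty t\,ds\Big)^2\right)\le4\pi\int_0^{1/\kappa}t'(s)^2\,s(1+Gs)\,ds .
\end{equation}
\end{prop}

\begin{proof}
\textsc{Step 1:} \textit{Reduction to functions supported in $[0,1/\kappa]$.}

\smallskip

Let $\tilde t=(t-t(1/\kappa))_+$.
Passing from $t$ to $\tilde t$ does not change the right hand side of \eqref{eq_limit}.
The expression $\int_0^{1/\kappa}t^2-\kappa(\int_0^{1/\kappa}t)^2$ is invariant under adding a constant to $t$, so it equals $\int_0^\infty\tilde t^2-\kappa(\int_0^\infty\tilde t)^2$.
Since $t$ is non-increasing,
$$
\int_{1/\kappa}^\infty t^2\le t(1/\kappa)\int_{1/\kappa}^\infty t\le\kappa\int_0^{1/\kappa}t\,\int_{1/\kappa}^\infty t\le\kappa\Big(\int_0^\infty t\Big)^2-\kappa\Big(\int_0^{1/\kappa}t\Big)^2 .
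$$
Therefore the left hand side of \eqref{eq_limit} does not decrease when we pass to $\tilde t$.
We may thus assume that $t=0$ on $[1/\kappa,\infty)$.
In particular, $t(1)=0$.

\medskip

\textsc{Step 2:} \textit{Orientable surfaces.}

\smallskip

For $m\ge2$ let $t_j=t(j/m)$ and $a_j=t_j-t_{j+1}\ge0$.
Take $h$ from Lemma \ref{lem_balance} and set $T=\sum_{j=1}^{m-1}a_j\Pi_j^h$.
At every point the eigenvalues of $T$ are $t_1,\dots,t_m$.
Hence $T\ge0$, $\tr T=\sum_jt_j$, and $|T|^2=\sum_jt_j^2$, and Lemma \ref{lem_bessel} applies.

We use \eqref{eq_rayleigh} for the components of $T$ in an orthonormal basis of the Hermitian matrices and sum.
By Lemmas \ref{lem_bessel} and \ref{lem_energy},
\begin{equation}\label{eq_discrete}
\lambda_k(\mu)\left(\sum_{j=1}^mt_j^2-\frac\kappa m\Big(\sum_{j=1}^mt_j\Big)^2\right)\le4\pi\sum_{j=1}^{m-1}(t_j-t_{j+1})^2\,j(m+jG).
\end{equation}
After division by $m$ the right hand side reads
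$$
\frac{4\pi}m\sum_{j=1}^{m-1}\big(m(t_j-t_{j+1})\big)^2\,\frac jm\Big(1+G\frac jm\Big).
$$
All three sums are now Riemann sums, and \eqref{eq_limit} follows as $m\to\infty$.

\medskip

\textsc{Step 3:} \textit{Non-orientable surfaces.}

\smallskip

Let $\tilde\Sigma$ be the orientation cover and $\iota$ its deck transformation.
The genus of $\tilde\Sigma$ is $G+1$.
Construct $T$ on $\tilde\Sigma$ as in Step 2, using the $\iota$-invariant weight that projects to $\mu$.
Then $S=T+T\circ\iota$ descends to $\Sigma$ and satisfies the assumptions of Lemma \ref{lem_bessel} with $\tau=2\sum_jt_j$.
The product of two non-negative matrices has non-negative trace, so $|S|^2\ge2\sum_jt_j^2$.
Moreover,
$$
\int_\Sigma|dS|^2=\frac12\int_{\tilde\Sigma}|dS|^2\le2\int_{\tilde\Sigma}|dT|^2 .
$$
Applying \eqref{eq_rayleigh} to the components of $S$ and dividing by two, we obtain \eqref{eq_discrete} with $\kappa=2k$.
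We conclude as before.
\end{proof}

Two explicit choices of $t$ are enough for the applications.

\begin{cor}\label{cor_explicit}
Let $k\ge1$.
If $\Sigma$ is orientable of genus $\gamma$, then for every $c>k$
\begin{equation}\label{eq_exp}
\Big(1-\frac kc\Big)\lambda_k(\mu)\le4\pi c+2\pi(\gamma-1)_+ .
\end{equation}
If $\Sigma$ is non-orientable and $\chi(\Sigma)\le0$, then
\begin{equation}\label{eq_rat}
\lambda_k(\mu)\le160\pi k-\frac{16\pi}9\chi(\Sigma).
\end{equation}
\end{cor}

\begin{proof}
On the right hand side of \eqref{eq_limit} we may replace $G$ by $G_+$ and integrate over $[0,\infty)$.
For $t=e^{-2cs}$ we have
$$
\int t=\frac1{2c},\qquad\int t^2=\frac1{4c},\qquad\int t'^2s=\frac14,\qquad\int t'^2s^2=\frac1{8c}.
$$
Inserting these values and multiplying by $4c$ gives \eqref{eq_exp}.
For $t=(1+cs)^{-2}$ we have
$$
\int t=\frac1c,\qquad\int t^2=\frac1{3c},\qquad\int t'^2s=\frac15,\qquad\int t'^2s^2=\frac2{15c}.
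$$
With $\kappa=2k$ this gives $(1-6k/c)\lambda_k(\mu)\le\frac{12\pi}5c+\frac{8\pi}5G$.
The choice $c=60k$ yields \eqref{eq_rat}.
\end{proof}

\section{Proofs of main results}\label{sec_proofs}

\subsection{Eigenvalues}

\begin{proof}[Proof of Theorem \ref{main_3}]
We scale to $\area(\Sigma,g)=1$, so that the model surface has curvature $-4\pi G$.
There, a circle enclosing area $s$ has squared length $4\pi s(1+Gs)$.
Written as a function of $s\in[0,1/k]$, a rotationally symmetric function $\phi$ on $B$ therefore satisfies
$$
\int_B\phi^2=\int_0^{1/k}\phi^2\,ds,\qquad\int_B|d\phi|^2=4\pi\int_0^{1/k}\phi'^2\,s(1+Gs)\,ds .
$$
Let $\phi$ be a rotationally symmetric eigenfunction for $\lambda_{\rm rad}(B)$.
It is smooth in $s$, has mean zero, and changes sign exactly once by Sturm's theorem.
The function $4\pi s(1+Gs)\phi'$ vanishes at both endpoints and has derivative $-\lambda_{\rm rad}(B)\phi$, so it does not change sign.
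We may thus assume that $\phi$ is non-increasing.
Let $t=\phi-\phi(1/k)$ on $[0,1/k]$ and $t=0$ elsewhere.
Then \eqref{eq_limit} reads
$$
\lambda_k(\Sigma,g)\int_B\phi^2\le\int_B|d\phi|^2=\lambda_{\rm rad}(B)\int_B\phi^2 .
$$
Finally, \eqref{eq_explicit} is \eqref{eq_exp} with $c=k+\sqrt{k^2+k(\gamma-1)/2}$.
\end{proof}

\subsection{Closed minimal surfaces}

The following lemma is essentially contained in \cite{GNS}.
We give a proof in Appendix \ref{sec_app}.

\begin{lemma}\label{lem_sign}
Let $\Sigma$ be a closed Riemannian surface and $V\in L^\infty(\Sigma)$.
There is $W\in L^\infty(\Sigma)$ with $W\ge0$, $\ind(W)\le\ind(V)$, and $\int_\Sigma W\ge\int_\Sigma V$.
\end{lemma}

\begin{prop}\label{prop_potential}
Let $\Sigma$ be a closed Riemannian surface and $V\in L^\infty(\Sigma)$ with $\ind(V)\le k$, where $k\ge0$.
If $\Sigma$ is orientable of genus $\gamma\ge1$, then
\begin{align}
\int_\Sigma V&\le\frac{64\pi}3k+\frac{8\pi}3(\gamma-1),\label{eq_pot_1}\\
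\int_\Sigma V&\le\frac{256\pi}{15}k+\frac{16\pi}5(\gamma-1).\label{eq_pot_2}
\end{align}
If $\Sigma$ is a sphere, then $\int_\Sigma V\le16\pi k$.
If $\Sigma$ is non-orientable and $\chi(\Sigma)\le0$, then $\int_\Sigma V\le160\pi k-\frac{16\pi}9\chi(\Sigma)$.
\end{prop}

\begin{proof}
All right hand sides are non-negative, so we may assume $\int_\Sigma V>0$.
Then $Q_V(1)<0$, and hence $k\ge1$.
Take $W$ from Lemma \ref{lem_sign} and let $\mu$ be the weight with density $W/\int_\Sigma W$.
If we had $\lambda_k(\mu)<\int_\Sigma W$, then $Q_W$ would be negative definite on the span of $\phi_0,\dots,\phi_k$.
This is impossible, and therefore
$$
\int_\Sigma V\le\int_\Sigma W\le\lambda_k(\mu).
$$
The first three bounds follow from \eqref{eq_exp} with $c=4k$, $c=8k/3$, and $c=2k$, respectively.
The last one follows from \eqref{eq_rat}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main_1}]
Let $k=\ind(\Sigma)$.
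By \eqref{eq_gauss} and the Gauss--Bonnet theorem,
$$
\int_\Sigma V_\Sigma=\frac12\int_\Sigma\left(R+|A|^2\right)+4\pi(\gamma-1)=\int_\Sigma\left(R-\Ric(\nu,\nu)\right)+8\pi(\gamma-1).
$$
For $\gamma\ge1$ we insert the first expression into \eqref{eq_pot_1} and the second into \eqref{eq_pot_2}.
This gives
\begin{align*}
\frac{4\pi}3(\gamma-1)+\frac12\int_\Sigma\left(R+|A|^2\right)&\le\frac{64\pi}3k,\\
\frac{24\pi}5(\gamma-1)+\int_\Sigma\left(R-\Ric(\nu,\nu)\right)&\le\frac{256\pi}{15}k,
\end{align*}
which are \eqref{eq_main_scal} and \eqref{eq_main_ric}.
For $\gamma=0$ we insert the first expression into $\int_\Sigma V_\Sigma\le16\pi k$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor_main}]
Let again $k=\ind(\Sigma)$.
In (i) we may assume $\gamma\ge1$.
The integral in \eqref{eq_main_ric} is positive, so $k\ge1$ and $\gamma<\frac{32}9k+1$.
For $k=1$ and $k=2$ this forces $\gamma\le4$ and $\gamma\le8$, respectively, and for $k\ge3$ we have $\frac{32}9k+1\le4k$.
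Part (ii) is immediate from \eqref{eq_main_scal} and the estimate for $\gamma=0$.
Part (iii) follows from \eqref{eq_main_ric}, because $\Ric$ is bounded and the monotonicity formula bounds $\area(\Sigma)$ from below by a positive constant depending only on $N$.
\end{proof}

\subsection{Cross caps and boundary components}

\begin{proof}[Proof of Theorem \ref{main_2} (i)]
We may assume $\chi(\Sigma)\le0$.
By \eqref{eq_gauss} and Proposition \ref{prop_potential},
$$
-2\pi\chi(\Sigma)\le\int_\Sigma V_\Sigma\le160\pi\ind(\Sigma)-\frac{16\pi}9\chi(\Sigma),
$$
which rearranges to the assertion.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main_2} (ii)]
Here $k=\ind(\Sigma)$ is the index on $W^{1,2}(\Sigma)$ of
$$
Q(u)=\int_\Sigma\left(|du|^2-V_\Sigma u^2\right)-\int_{\partial\Sigma}qu^2 ,
$$
where $q$ is the second fundamental form of $\partial N$ evaluated on $(\nu,\nu)$.
Since $\Sigma$ meets $\partial N$ orthogonally, $q=H_{\partial N}-k_g$, where $H_{\partial N}\ge0$ is the mean curvature of $\partial N$ and $k_g$ the geodesic curvature of $\partial\Sigma$.
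By \eqref{eq_gauss} and the Gauss--Bonnet theorem,
$$
M:=\int_\Sigma V_\Sigma+\int_{\partial\Sigma}q\ge2\pi(2\gamma-2+b).
$$

Attach $b$ discs to $\Sigma$ and extend the metric smoothly to the resulting closed surface $\hat\Sigma$ of genus $\gamma$.
Extend $V_\Sigma$ by zero.
Let $q_\eps$ be the function that equals $q/\eps$ on a collar of $\partial\Sigma$ of width $\eps$, is constant along normal geodesics there, and vanishes elsewhere.
The fundamental theorem of calculus and the trace inequality give
$$
\Big|\int_{\partial\Sigma}qu^2-\int_{\hat\Sigma}q_\eps u^2\Big|\le\delta\int_{\hat\Sigma}\left(|du|^2+u^2\right),\qquad\delta=C\eps^{1/2}.
$$
Thus $Q(u|_\Sigma)\le(1+\delta)Q_{V_\eps}(u)$ for all $u\in W^{1,2}(\hat\Sigma)$, where $V_\eps=(V_\Sigma+q_\eps-\delta)/(1+\delta)$.
If $Q_{V_\eps}$ is negative definite on a subspace, then restriction to $\Sigma$ is injective on it and $Q$ is negative definite on its image.
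Hence $\ind(V_\eps)\le k$.

Since $\int_{\hat\Sigma}V_\eps\to M$ as $\eps\to0$, the bounds of Proposition \ref{prop_potential} hold for $M$.
For $\gamma\ge1$, \eqref{eq_pot_1} gives $\gamma-1+\frac32b\le16k$.
For $\gamma=0$ we obtain $b-2\le8k$.
In both cases $\gamma+\frac32b\le16k+3$.
\end{proof}

\appendix

\section{Proof of Lemma \ref{lem_sign}}\label{sec_app}

\begin{proof}
Let $k=\ind(V)$, fix $\Lambda>\|V\|_{L^\infty}$, and put $\mathcal B=\{W\in L^\infty(\Sigma):|W|\le\Lambda\}$.
Negative definiteness of $Q_W$ on a fixed finite dimensional space is a weak-$*$ open condition on $W$.
The set $\{W\in\mathcal B:\ind(W)\le k\}$ is therefore weak-$*$ compact, and it contains $V$.
Let $W$ maximize $\int_\Sigma W$ on this set.
We show that $W\ge0$.

Let $\mathcal K$ be the kernel of $\Delta-W$.
We claim that there is no $v\in\mathcal B-W$ with $\int v>0$ and $\int vu^2<0$ for all $u\in\mathcal K\setminus\{0\}$.
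Suppose that $v$ is such a function.
Let $Z\subset W^{1,2}(\Sigma)$ be the $L^2$-orthogonal complement of the eigenfunctions of $\Delta-W$ with negative eigenvalue.
It has codimension at most $k$.
Write $u\in Z$ as $u=u_0+u_1$ with $u_0\in\mathcal K$ and $u_1\perp\mathcal K$.
For constants $c,C,C'>0$ and with $L^2$-norms, we have $Q_W(u)\ge c\|u_1\|^2$ and
$$
-\int vu^2\ge c\|u_0\|^2-C\|u_0\|\|u_1\|-C\|u_1\|^2\ge-C'\|u_1\|^2 .
$$
Thus $Q_{W+\eps v}\ge0$ on $Z$ for small $\eps>0$.
This means $\ind(W+\eps v)\le k$, contradicting the choice of $W$.

Let $\mathcal C$ be the convex hull of the constant function $1$ and the functions $-u^2$ with $u\in\mathcal K$ and $\|u\|=1$.
It is a compact subset of a finite dimensional space.
The claim says that $\min_{F\in\mathcal C}\int vF\le0$ for every $v\in\mathcal B-W$.
By the minimax theorem there is a single $F\in\mathcal C$ with $\int vF\le0$ for all these $v$.
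Write $F=\theta-\rho$ with $\theta\in[0,1]$, $\rho=\sum_iu_i^2$, $u_i\in\mathcal K$, and $\int\rho=1-\theta$.
Taking $v=\Lambda\operatorname{sign}(F)-W$, we find that almost everywhere
$$
W=\Lambda\ \text{ on }\{\rho<\theta\},\qquad W=-\Lambda\ \text{ on }\{\rho>\theta\}.
$$

By elliptic regularity $\rho\in W^{2,p}(\Sigma)$ for all $p<\infty$, and
\begin{equation}\label{eq_rho}
\tfrac12\Delta\rho=W\rho-\sum_i|du_i|^2 .
\end{equation}
Testing \eqref{eq_rho} against $(\rho-\theta)_+$ gives
$$
\frac12\int|d(\rho-\theta)_+|^2\le-\Lambda\int\rho\,(\rho-\theta)_+ .
$$
Hence $\rho\le\theta$ everywhere.
Since $\int\rho=1-\theta$, this also shows $\theta>0$.
On $\{\rho<\theta\}$ we have $W=\Lambda>0$.
On $\{\rho=\theta\}$ we have $\Delta\rho=0$ almost everywhere, so that $W=\theta^{-1}\sum_i|du_i|^2\ge0$ there by \eqref{eq_rho}.
\end{proof}

\end{document}
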